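\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{teo}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{prob}[prop]{Problem}
\theoremstyle{remark}
\newtheorem{oss}[prop]{Remark}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Pic}{\operatorname{Pic}}

\title[The dimension of the Koszul loci]{The dimension of the Koszul loci in the moduli space of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
\noindent For $p\geq 1$ and $g\geq 2p+3$, we show that the locus of curves of genus $g$ whose canonical bundle fails property $N_p$ has dimension $2g+2p-1$, and that the $(p+2)$-gonal locus is its only component of this dimension. Every other component has dimension at most $\max\{2g-2,(7g+10p)/4\}$. Thus Green's conjecture is correct about the dimension and the largest component of every Koszul locus.
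\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Fix integers $p\geq 1$ and $g\geq 2p+3$, and let $C$ be a smooth curve of genus $g$. The Koszul cohomology group $K_{p,2}(C,\omega_C)$ vanishes exactly when $\omega_C$ has property $N_p$, that is, when it embeds $C$ as a projectively normal curve whose ideal is generated by quadrics and whose resolution is linear for $p$ steps. The curves for which this fails form the closed \emph{Koszul locus}
$$\K_{g,p}:=\left\{[C]\in\M_g : K_{p,2}(C,\omega_C)\neq 0\right\}.$$
Green and Lazarsfeld proved in \cite[Appendix]{GR} that $\K_{g,p}$ contains all curves of Clifford index at most $p$, and Green's conjecture \cite{GR} asserts that it contains no others. In particular it contains the locus $\M^1_{g,p+2}$ of curves with a $g^1_{p+2}$, which is irreducible of dimension $2g+2p-1$ (see \cite{AC}).

The inclusion can be strict. Smooth plane quintics and the half-canonical curves of \cite{ELMS} are classical examples, and they come from the loci $\mathcal{S}^r_g$ of theta characteristics with $r+1$ sections. For these loci Nagaraj \cite{NAG} identified the conormal space with the image of a Gaussian map, and Benzo \cite{BE} used this to construct components of the expected codimension. Here Gaussian maps will serve a different purpose: to bound the dimension of \emph{all} the components of a locus, including those of which no member is known.

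\begin{prob}\label{problem}
What is the dimension of $\K_{g,p}$? How large can its components other than $\M^1_{g,p+2}$ be?
\end{prob}

The locus $\K_{g,p}$ is known for $p=1$ by the theorem of Enriques, Babbage and Petri, for $p=2$ by \cite{V0,SCH}, and for $g=2p+3$ by \cite{HR,V2}. Green's conjecture has also been proved for the general curve of each gonality \cite{V1,V2,TEI2,AP} and for curves on $K3$ surfaces \cite{AF}, among other families. Such results do not limit the size of a hypothetical further component. The work closest to ours is that of Aprodu \cite{AP}, who showed that a curve with extra syzygies carries an unexpectedly large family of pencils. As far as we know, the dimension of $\K_{g,p}$ had not been determined in general. We prove the following

\begin{teo}\label{main}
Let $p\geq1$ and $g\geq 2p+3$. Then $\dim\K_{g,p}=2g+2p-1$, and $\M^1_{g,p+2}$ is the only irreducible component of this dimension. Every other component $Z$ satisfies
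$$\dim Z\leq\max\left\{2g-2,\ \frac{7g+10p}{4}\right\}.$$
In particular $\dim Z\leq 2g-2$ if $g\geq 10p+5$.
\end{teo}

So the general member of \emph{any} irreducible family of curves with at least $2g+2p$ moduli has property $N_p$, and this number cannot be lowered. Inside a gonality locus, the theorem extends Green's conjecture from the general point to the complement of a small subset.

\begin{cor}\label{strata}
Let $4\leq k\leq (g+2)/2$. Green's conjecture holds for all curves of genus $g$ and gonality $k$ outside a closed subset of $\M^1_{g,k}$ whose codimension is at least $3$, and at least
$$\min\left\{2k-3,\ \frac{g-2k+10}{4}\right\}.$$
\end{cor}

Through Aprodu's work, Theorem \ref{main} follows from a statement in Brill--Noether theory. The variety $G^1_{g-p-1}(C)$ of pencils of degree $g-p-1$ has expected dimension $g-2p-4$. Consider the closed locus where this number is exceeded:
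$$\E_{g,p}:=\left\{[C]\in\M_g : \dim G^1_{g-p-1}(C)\geq g-2p-3\right\}.$$

\begin{teo}\label{excess}
Theorem \ref{main} holds with $\E_{g,p}$ in place of $\K_{g,p}$.
\end{teo}

For the first values of $p$ the curves of $\E_{g,p}$ are the subject of the theorems of Martens, Mumford and Keem \cite[IV.5]{ACGH}. Theorem \ref{excess} is a counterpart of these for every $p$, at the level of dimensions.

The proof goes as follows. Let $C$ be a general point of a subvariety $Z\subset\M_g$, and let $W\subset H^0(\omega_C^2)$ be the conormal space of $Z$. To every pencil $l$ on $C$ the Gaussian map attaches a subspace $\Lambda(l)\subset W$, which is nonzero if $l$ is base point free and moves in a family of excessive dimension. A nonzero quadratic differential lies in only finitely many $\Lambda(l)$. Hence a large family of pencils forces $W$ to be large, and this already gives the dimension of $\E_{g,p}$. To separate the gonality locus from the other components we use two more facts:
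\begin{itemize}
\item[(a)] if $\dim Z\geq 2g-1$, the subspaces attached to unrelated pencils meet trivially;
\item[(b)] by specializing a pencil until it has as many base points as possible, one finds a single pencil $l_0$ with $\Lambda(l_0)$ large.
\end{itemize}
Together they produce two disjoint projective varieties of large dimension in $\PP(W)$.

Several ingredients are classical. The link between the Petri map and conormal vectors, and the estimate for normal sheaves behind (a), are due to Arbarello and Cornalba \cite{AC2,AC}. The dimension count is modelled on Teixidor's bound for $\mathcal{S}^r_g$ \cite{TEI}. The acquisition of base points in (b) is the idea of Fulton, Harris and Lazarsfeld \cite{FHL}.

The ground field is $\mathbb{C}$. A \emph{pencil} is a pair $l=(A,U)$, with $A\in\Pic(C)$ and $U\subset H^0(A)$ of dimension $2$. It may be incomplete and may have base points. We write $C_{(e)}$ for the $e$-th symmetric product and $\PP(W)$ for the space of lines in $W$. The empty set has negative dimension. Throughout,
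$$m:=g-2p-2,\qquad \kappa(A):=h^0(\omega_C\otimes A^{-2}).$$
Note that $m$ is the codimension of $\M^1_{g,p+2}$ in $\M_g$.

\section{Preliminary results}

\subsection{Generalities about syzygies and pencils}
For a line bundle $L$ on a curve $Y$, with $V=H^0(L)$, the group $K_{i,j}(Y,L)$ is the cohomology of the Koszul complex
$$\wedge^{i+1}V\otimes H^0(L^{j-1})\to\wedge^{i}V\otimes H^0(L^{j})\to\wedge^{i-1}V\otimes H^0(L^{j+1}).$$
We refer to \cite{GR,AN} for its basic properties, among them the duality $K_{p,2}(C,\omega_C)\cong K_{g-2-p,1}(C,\omega_C)^\vee$. The one deep result we use is the following. For smooth curves it combines \cite{HR} and \cite{V2}. The extension to nodal curves is proved in \cite{AP}, where it is the main step towards Theorem 2.

\begin{teo}[Hirschowitz--Ramanan, Voisin, Aprodu]\label{hrva}
Let $Y$ be an irreducible curve of arithmetic genus $2q+1\geq5$, with at most nodes and with $\omega_Y$ very ample. If $K_{q,1}(Y,\omega_Y)\neq0$, then $Y$ carries a torsion free sheaf $F$ of rank one with $\chi(F)=1-q$ and $h^0(F)\geq2$.
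\end{teo}

The next statement is Aprodu's criterion \cite[Theorem 2]{AP}. We recall his argument, because we need it with no assumption on the gonality.

\begin{prop}\label{inclusions}
One has $\M^1_{g,p+2}\subset\K_{g,p}\subset\E_{g,p}$.
\end{prop}

\begin{proof}
The first inclusion is the nonvanishing theorem of \cite[Appendix]{GR}. Let $[C]\in\K_{g,p}$. It is enough to find $n$ with
\begin{equation}\label{growth}
0\leq n\leq m-1,\qquad \dim G^1_{p+2+n}(C)\geq n,
\end{equation}
since adding $m-1-n$ arbitrary base points then gives $\dim G^1_{g-p-1}(C)\geq m-1$. We may assume that $C$ is not hyperelliptic, as otherwise $n=0$ will do.

Put $q=g-2-p\geq2$, and let $Y$ be obtained from $C$ by identifying $m-1$ general pairs of points $(x_i,y_i)$. Then $p_a(Y)=2q+1$ and $\omega_Y$ is very ample. The inclusion $H^0(\omega_C)\subset H^0(\omega_Y)$ induces an injection $K_{q,1}(C,\omega_C)\to K_{q,1}(Y,\omega_Y)$, so Theorem \ref{hrva} applies. The sheaf $F$ is the direct image of a line bundle on a partial normalization $Y'$ of $Y$. If $Y'$ has $n$ nodes, this line bundle has degree $g+n-q=p+2+n$. Two of its sections define a pencil on $C$ such that each of the corresponding $n$ divisors $x_i+y_i$ lies in a member of the pencil. For a fixed pencil, such $n$-tuples of pairs form a set of dimension $n$ in $C^{2n}$. As the pairs were general, \eqref{growth} follows.
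\end{proof}

Let $l=(A,U)$ be a base point free pencil of degree $d$. By the base point free pencil trick, the kernel of its Petri map has dimension $\kappa(A)$. The description of the tangent space in \cite[IV.4]{ACGH} then gives
\begin{equation}\label{tangent}
\dim_l G^1_d(C)\leq 2d-g-2+\kappa(A).
\end{equation}

\subsection{The Gaussian map of a pencil}
Let $l=(A,U)$ be a pencil, and let $s,t$ be a basis of $U$. The Gaussian map of $A$ sends $s\wedge t$ to the nonzero section
$$w(l):=s\,dt-t\,ds\in H^0(\omega_C\otimes A^2),$$
which $l$ determines up to a scalar. Define
$$\Lambda(l):=w(l)\cdot H^0(\omega_C\otimes A^{-2})\subset H^0(\omega_C^2).$$
This subspace has dimension $\kappa(A)$, so it is zero if $\deg A\geq g$. If $l$ is base point free and defines $\phi:C\to\PP^1$, then $w(l)$ is the differential $T_C\to\phi^*T_{\PP^1}\cong A^2$. If $l=l_0+B$, where $B$ is an effective divisor with equation $\sigma$, then $w(l)=\sigma^2w(l_0)$, and therefore
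\begin{equation}\label{basepoints}
\Lambda(l_0+B)\subset\Lambda(l_0).
\end{equation}

\begin{lem}\label{finite}
Let $G\subset G^1_d(C)$ be a nonempty closed subset such that $\kappa(A)\geq b\geq1$ for all $(A,U)\in G$. Then
$$\Sigma(G):=\bigcup_{l\in G}\PP(\Lambda(l))\subset|\omega_C^2|$$
is closed, and $\dim\Sigma(G)\geq\dim G+b-1$.
\end{lem}

\begin{proof}
Let $P\subset G\times C_{(2g-2-2d)}$ be the closed set of pairs $((A,U),D)$ with $A^2(D)\cong\omega_C$. Its fibres over $G$ have dimension at least $b-1$, and $\Sigma(G)$ is the image of the morphism
$$P\to|\omega_C^2|,\qquad (l,D)\mapsto \operatorname{div}w(l)+D.$$
It remains to see that this morphism has finite fibres. An effective divisor has finitely many effective subdivisors $D$, and each $D$ leaves finitely many choices for $A$. For fixed $A$, the map $U\mapsto\operatorname{div}w(A,U)$ is a linear projection of the Pl\"ucker embedding of $\mathrm{Gr}(2,H^0(A))$. It is defined everywhere, hence finite.
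\end{proof}

\subsection{Deformations of maps}\label{setup}
Let $Z\subset\M_g$ be an irreducible subvariety of codimension $c$. Choose a family of smooth curves $\mathcal{C}\to S$, with $S$ smooth and irreducible, whose moduli map $S\to Z$ is dominant and generically finite. After shrinking $S$, the Kodaira--Spencer map $T_sS\to H^1(T_{C_s})$ is injective for all $s\in S$. A \emph{general curve of $Z$} means a fibre $C=C_s$ over a suitable dense open subset of $S$. We denote by
$$W\subset H^0(\omega_C^2)$$
the annihilator of $T_sS$ under Serre duality, so that $\dim W=c$.

\begin{prop}\label{conormal}
Let $C$ be a general curve of $Z$. Then $\Lambda(l)\subset W$ for every pencil $l$ on $C$.
\end{prop}

\begin{proof}
By \eqref{basepoints} it suffices to treat base point free pencils of degree at most $g-1$. The nonconstant maps of such degrees from the fibres of $\mathcal{C}$ to $\PP^1$ form a scheme $H$ of finite type over $S$. By generic smoothness and noetherian induction, we may shrink $S$ so that $H_{\mathrm{red}}$ is a finite union of locally closed subvarieties, each smooth over $S$. Then every $\phi\in H_s$ extends to first order along every $\xi\in T_sS$. This means that $\xi$ lies in the kernel of
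$$d\phi: H^1(T_C)\to H^1(\phi^*T_{\PP^1}).$$
If $\phi$ is defined by $l=(A,U)$, the Serre dual of this map is multiplication by $w(l)$ on $H^0(\omega_C\otimes A^{-2})$. Hence $\xi$ annihilates $\Lambda(l)$.
\end{proof}

\begin{cor}\label{firstbound}
Let $C$ be a general curve of $Z$, and let $G$ and $b$ be as in Lemma \ref{finite}. Then $\Sigma(G)\subset\PP(W)$ and $c\geq\dim G+b$. \qed
\end{cor}

\begin{oss}
If $L$ is a theta characteristic with $h^0(L)=r+1\geq2$, then $\kappa(L)=1$. Taking $G=\mathrm{Gr}(2,H^0(L))$ one recovers the theorem of \cite{TEI} that $\mathcal{S}^r_g$ has codimension at least $2r-1$.
\end{oss}

\begin{prop}\label{disjoint}
Assume that $\dim Z\geq 2g-1$, and let $C$ be a general curve of $Z$. Let $l_0=|A_0|$ be a complete base point free pencil on $C$, and let $l=(A,U)$ be any pencil. If $\Lambda(l_0)\cap\Lambda(l)\neq0$, then $h^0(A\otimes A_0^{-1})>0$.
\end{prop}

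\begin{proof}
Set $Q=\PP^1\times\PP^1$. For a nonconstant map $\phi:C\to Q$, let $N_\phi$ be the cokernel of $T_C\to\phi^*T_Q$, and let $N'_\phi$ be the line bundle $N_\phi/\mathrm{torsion}$. We first show that a general curve of $Z$ has two properties.

\smallskip
$(i)$ \emph{It has no map of degree $e$, with $2\leq e\leq g-1$, onto a curve of genus $h\geq1$.} Indeed there are finitely many possible pairs $(e,h)$. For each of them the covers depend on at most $2g-2-e(2h-2)+3h-3\leq 2g-2$ moduli, a count which is valid also for $h=1$.

\smallskip
$(ii)$ \emph{It has no map $\phi:C\to Q$, birational onto its image and with both components of degree at most $g-1$, such that $H^1(N_\phi)\neq0$.} Such maps form a constructible subset of a scheme of finite type over $S$. Suppose that this subset dominates $S$. Then it contains a locally closed subvariety $H'$ which is \'etale over $S$. After shrinking $H'$, the line bundles $N'_\phi$ vary in a family, and the characteristic maps
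$$T_\phi H'\to H^0(N_\phi)\to H^0(N'_\phi)$$
form a morphism of vector bundles of constant rank. By duality there is a nonzero map $N_\phi\to\omega_C$, so $N'_\phi$ embeds in $\omega_C$ and
$$h^0(N'_\phi)\leq g<\dim H'.$$
Hence the kernel of this morphism is a nonzero subbundle of $TH'$. Take an analytic disc $\Delta\subset H'$ everywhere tangent to it. The induced map $\mathcal{C}_\Delta\to Q$ has rank one on a dense open set, so the irreducible curve $\phi_t(C_t)$ does not depend on $t\in\Delta$. Neither does its normalization $C_t$, which contradicts the injectivity of the Kodaira--Spencer map.

\smallskip
We can now prove the statement. By \eqref{basepoints} we may replace $l$ by its moving part. Both pencils have degree at most $g-1$, and together they define a map $\phi:C\to Q$. By assumption $w(l_0)u_0=w(l)u$ for some nonzero sections $u_0$ of $\omega_C\otimes A_0^{-2}$ and $u$ of $\omega_C\otimes A^{-2}$. Then
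$$(u_0,-u):\ \phi^*T_Q\cong A_0^2\oplus A^2\longrightarrow\omega_C$$
is a nonzero map vanishing on $T_C$, so $H^1(N_\phi)\neq0$. By $(ii)$ the map $\phi$ is not birational onto its image, and by $(i)$ it factors through some $\pi:C\to\PP^1$. Thus $A_0=\pi^*\mathcal{O}(a_0)$ and $A=\pi^*\mathcal{O}(a)$ with $a_0,a\geq1$. Since $h^0(A_0)=2$, we have $a_0=1$, and so $A\otimes A_0^{-1}=\pi^*\mathcal{O}(a-1)$ has a section.
\end{proof}

\section{Technical lemmas for the proof of the main result}

In this section $C$ is an arbitrary smooth curve of genus $g$.

\begin{lem}\label{double}
Let $A_0\in\Pic(C)$, and let $\mathcal{B}\subset C_{(\delta)}$ be a nonempty closed subset of dimension $f$. If $\kappa(A_0(B))\geq b\geq1$ for all $B\in\mathcal{B}$, then $\kappa(A_0)\geq b+2f$.
\end{lem}

\begin{proof}
The case $f=0$ is clear. Let $y_1,\dots,y_f$ be general points of $C$. The divisors $y_i+C_{(\delta-1)}$ are ample on $C_{(\delta)}$ (see \cite[VII.2]{ACGH}), so some $B\in\mathcal{B}$ contains all the $y_i$. Therefore
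$$h^0\bigl(\omega_C\otimes A_0^{-2}(-2y_1-\dots-2y_f)\bigr)\geq b\geq1.$$
In characteristic zero, a general double point imposes $\min\{2,v\}$ conditions on a $v$-dimensional space of sections of a line bundle. Since a nonzero section survives, each $2y_i$ imposes exactly two conditions.
\end{proof}

The next lemma is a version of the argument of \cite{FHL} for pencils which need not be complete.

\begin{lem}\label{bpf}
Let $T\subset G^1_e(C)$ be a closed subset consisting of base point free pencils. Then $\dim T\leq1$.
\end{lem}

\begin{proof}
Otherwise there is a smooth projective surface $T'$ with a generically finite map to a surface in $T$. Let $\mathcal{A}$ be the pull-back to $T'\times C$ of a Poincar\'e bundle normalized at a point of $C$. By \cite[VIII.2]{ACGH},
$$c_1(\mathcal{A})=e\eta+\gamma,\qquad \eta^2=\eta\gamma=0,\qquad\gamma^2=-2\eta\theta,$$
where $\eta$ is the class of a point of $C$, $\theta$ is the pull-back of the theta class, and $\gamma\in H^1(T')\otimes H^1(C)$. Let $\mathcal{U}$ be the tautological rank two bundle on $T'$, and put $u=c_1(\mathcal{U}^\vee)$. The evaluation map $\mathcal{U}\to\mathcal{A}$ vanishes nowhere on $T'\times C$, so
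$$0=c_2(\mathcal{U}^\vee\otimes\mathcal{A})=c_2(\mathcal{U}^\vee)+u\gamma+(eu-2\theta)\eta.$$
Comparing K\"unneth components gives $eu=2\theta$ and $u\gamma=0$. Multiplying the second equality by $\gamma$ gives $u\theta=0$. Hence $u^2=u\theta=\theta^2=0$ in rational cohomology. On the other hand, $G^1_e(C)$ is closed in a Grassmann bundle over $\Pic^e(C)$, so for $N\gg0$ the class $u+N\theta$ is the pull-back of an ample class. Its square is then positive, a contradiction.
\end{proof}

\begin{lem}\label{family}
Let $[C]\in\E_{g,p}\smallsetminus\M^1_{g,p+2}$. Then there are integers $n,b\geq1$ with $n+b=m$ and an irreducible closed subset $G\subset G^1_d(C)$, where $d=p+2+n$, such that
$$(*)\quad\left\{\begin{array}{ll}
(i)&\dim G=n;\\
(ii)&\text{the general pencil of $G$ is complete and base point free};\\
(iii)&\kappa(A)\geq b\text{ for all }(A,U)\in G.
\end{array}\right.$$
\end{lem}

\begin{proof}
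Let $d$ be the least integer such that $G^1_d(C)$ is nonempty and has dimension at least $d-p-2$. The assumptions give $p+3\leq d\leq g-p-1$. So $n:=d-p-2$ and $b:=m-n$ are positive, and
\begin{equation}\label{rho}
2d-g-2=n-b.
\end{equation}
By minimality, $\dim G^1_{d-1}(C)<n-1$. Let $G_0$ be a component of $G^1_d(C)$ of dimension at least $n$. It is not contained in the image of $G^1_{d-1}(C)\times C$, so its general member $(A,U)$ is base point free.

Suppose that this general member has $h^0(A)=r+1\geq3$. The image $X_0$ of $G_0$ in $\Pic^d(C)$ then has dimension at least $n-2(r-1)$. It is a proper subvariety because $d<g$, so it is not invariant under all the translations by $x-y$ with $x,y\in C$. Hence the line bundles $A(-y)$, with $A\in X_0$ and $y\in C$, form a variety of dimension $\dim X_0+1$. Each of them has at least $r$ sections, so
$$\dim G^1_{d-1}(C)\geq n-2(r-1)+1+2(r-2)=n-1,$$
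a contradiction. Thus the general member of $G_0$ is complete.

By \eqref{tangent} and \eqref{rho} we have $\kappa(A)\geq b$ at the general point of $G_0$, and then at every point by semicontinuity. Take for $G$ any $n$-dimensional irreducible closed subset of $G_0$ through a general point.
\end{proof}

\section{The main result}

Let $Z\subset\E_{g,p}$ be an irreducible subvariety which is not contained in $\M^1_{g,p+2}$, and let $c$ be its codimension in $\M_g$. Let $C$ be a general curve of $Z$, let $W$ be as in Subsection \ref{setup}, and fix $n,b,d$ and $G$ as in Lemma \ref{family}. Corollary \ref{firstbound} gives at once
\begin{equation}\label{weak}
c\geq n+b=m.
\end{equation}
We now improve this inequality. Let $X\subset\Pic^d(C)$ be the image of $G$. By $(*)$ it is irreducible of dimension $n$. For a line bundle $A_0$ on $C$, consider the closed subset
$$X(A_0):=\left\{A\in X : h^0(A\otimes A_0^{-1})>0\right\}.$$
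The first step is to find a pencil with large $\kappa$ inside a member of $X$.

\begin{prop}\label{descent}
There is a line bundle $A_0$ on $C$ such that $h^0(A_0)\geq2$, $X(A_0)\neq\emptyset$ and
$$\kappa(A_0)\geq b+\frac{n-1}{2}.$$
\end{prop}

\begin{proof}
Let $\delta\geq0$ be the largest degree of the base divisor of a pencil in $G$. Let $I\subset G\times C_{(\delta)}$ be the set of pairs $(l,B)$ such that $B$ is contained in the base divisor of $l$. It is nonempty, and it is the zero locus of the evaluation maps $U\to H^0(A_{|B})$, which form a section of a vector bundle of rank $2\delta$. So any irreducible component $I_0$ of $I$ has
$$\dim I_0\geq (n+\delta)-2\delta=n-\delta.$$
Let $T\subset G^1_{d-\delta}(C)$ be the image of $I_0$ under $(l,B)\mapsto l-B$, and put $t=\dim T$. The set $T$ is closed, and by the choice of $\delta$ all its members are base point free. Lemma \ref{bpf} gives $t\leq1$.

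Pick $(A_0,U_0)\in T$. The fibre of $I_0$ over it is a nonempty closed subset of $C_{(\delta)}$ of dimension at least $n-\delta-t$, consisting of divisors $B$ with $A_0(B)\in X$. In particular $X(A_0)\neq\emptyset$. By $(*)(iii)$ and Lemma \ref{double},
$$\kappa(A_0)\geq b+2(n-\delta-t).$$
On the other hand, \eqref{tangent} and \eqref{rho} give $t\leq n-b-2\delta+\kappa(A_0)$, that is,
$$\kappa(A_0)\geq b-n+2\delta+t.$$
Adding the two inequalities, we get $2\kappa(A_0)\geq 2b+n-t\geq 2b+n-1$.
\end{proof}

The second step shows that such a pencil takes up room in $W$ which \eqref{weak} has not counted.

\begin{prop}\label{room}
Assume that $\dim Z\geq2g-1$. Let $A_0$ be a line bundle with $h^0(A_0)\geq2$ and $X(A_0)\neq\emptyset$. Then
$$c\geq m-1+\frac{\kappa(A_0)+b}{2}.$$
\end{prop}

\begin{proof}
Subtracting an effective divisor from $A_0$ can only increase $\kappa(A_0)$ and $X(A_0)$. By subtracting general points, and then the base divisor, we may therefore assume that $l_0=|A_0|$ is a complete base point free pencil.

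Put $f=\dim X(A_0)$. The effective divisors $B$ with $A_0(B)\in X$ form a closed set of dimension at least $f$, so Lemma \ref{double} gives
\begin{equation}\label{fbound}
f\leq\frac{\kappa(A_0)-b}{2}.
\end{equation}
Moreover $f\leq n-1$. Indeed, if $|A|$ is a complete base point free pencil and $A\in X(A_0)$, then $A\cong A_0$. Since $X$ contains infinitely many complete base point free pencils, $X(A_0)\neq X$.

Let $X'$ be the intersection of $X$ with $f+1$ general very ample divisors of $\Pic^d(C)$. It is nonempty, has dimension $n-f-1$, and is disjoint from $X(A_0)$. Let $G'$ be its preimage in $G$. By Lemma \ref{finite} and Proposition \ref{conormal}, both $\Sigma(G')$ and $\PP(\Lambda(l_0))$ are nonempty closed subsets of $\PP(W)\cong\PP^{c-1}$, with
$$\dim\Sigma(G')\geq m-f-2,\qquad\dim\PP(\Lambda(l_0))=\kappa(A_0)-1.$$
By Proposition \ref{disjoint} they are disjoint, so their dimensions add up to at most $c-2$. This gives $c\geq m-1+\kappa(A_0)-f$, and \eqref{fbound} concludes the proof.
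\end{proof}

\begin{teo}\label{codim}
Let $Z\subset\E_{g,p}$ be an irreducible subvariety of dimension at least $2g-1$ which is not contained in $\M^1_{g,p+2}$. Then its codimension $c$ in $\M_g$ satisfies
$$c\geq\frac{5m-2}{4}\qquad\text{and}\qquad c\geq m+1.$$
\end{teo}

\begin{proof}
Propositions \ref{descent} and \ref{room}, together with $n=m-b$ and $b\geq1$, give
$$c\geq m-1+b+\frac{n-1}{4}=\frac{5m-2}{4}+\frac{3(b-1)}{4}\geq\frac{5m-2}{4}.$$
For $m\geq3$ this implies $c\geq m+1$.

As $n$ and $b$ are positive, only the case $m=2$, $n=b=1$ remains. By \eqref{weak} we have to exclude $c=2$. Here $X$ is a curve. Let $X^\circ\subset X$ be the dense open set of complete base point free pencils. By Proposition \ref{disjoint}, the nonzero subspaces $\Lambda(|A|)\subset W$, for $A\in X^\circ$, meet pairwise in zero. If $\dim W=2$, they are distinct lines, and $A\mapsto\Lambda(|A|)$ is an injective morphism $X^\circ\to\PP(W)\cong\PP^1$. Then $X$ is a rational curve in $\Pic^d(C)$, which is impossible.
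\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{excess}]
Let $Z$ be a component of $\K_{g,p}$ or of $\E_{g,p}$ which is not contained in $\M^1_{g,p+2}$. By Proposition \ref{inclusions}, $Z\subset\E_{g,p}$ in both cases. Either $\dim Z\leq2g-2$, or Theorem \ref{codim} applies and gives
$$\dim Z\leq 3g-3-\frac{5m-2}{4}=\frac{7g+10p}{4},\qquad \dim Z\leq 3g-4-m=2g+2p-2.$$
In either case $\dim Z<2g+2p-1$. Both loci contain the irreducible variety $\M^1_{g,p+2}$, which has dimension $2g+2p-1$. It is therefore a component, and the only one of maximal dimension. Finally, $(7g+10p)/4<2g-1$ when $g\geq10p+5$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{strata}]
Put $p=k-3$, and let $C$ have gonality $k$. Its Clifford index is at most $k-2$. If $[C]\notin\K_{g,p}$, the nonvanishing theorem shows that the Clifford index equals $k-2$, and that $\omega_C$ satisfies $N_{k-3}$ but not $N_{k-2}$. This is Green's conjecture for $C$. Otherwise $[C]$ lies on a component of $\K_{g,p}$ different from $\M^1_{g,k-1}$. By Theorem \ref{main} these components have dimension at most $2g+2k-8$, and at most $\max\{2g-2,(7g+10k-30)/4\}$. It remains to subtract these numbers from $\dim\M^1_{g,k}=2g+2k-5$.
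\end{proof}

Theorem \ref{main} applies to any locus whose components have a known lower bound on their dimension. For theta characteristics, Harris \cite{HA} proved that every component of $\mathcal{S}^r_g$ has codimension at most $\binom{r+1}{2}$, and we obtain

\begin{cor}
If $g\geq\binom{r+1}{2}+2p+3$, then the canonical bundle of the general curve of every irreducible component of $\mathcal{S}^r_g$ has property $N_p$. \qed
\end{cor}

\begin{oss}
The bound $2g+2p-2$ for the smaller components of $\K_{g,p}$ is attained for $(g,p)=(6,1)$ by the $12$-dimensional locus of plane quintics. This is the image of the component of $\mathcal{S}^2_6$ from which the induction of \cite{BE} starts. The bound $2g-2$ in Theorem \ref{excess} is attained by the bielliptic locus, which lies in $\E_{g,1}$ and not in $\M^1_{g,3}$ for $g\geq6$.

We do not expect the coefficient $5/4$ in Theorem \ref{codim} to be optimal. Our method does not exclude small components, so it does not decide Green's conjecture for individual curves. When $k$ is close to $g/2$, Corollary \ref{strata} gives only a bounded codimension. One way to improve this would be an analogue of Proposition \ref{disjoint} for more than two pencils.
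\end{oss}

\end{document}
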